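\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Iterative Relaxation for Fair Max-Min Diversification\\ and Haxell's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  In \emph{Fair Max-Min Diversification}, the~$n$ points of a metric space are
  divided into~$m$ groups, and we must select exactly~$k_i$ points from the
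  $i$th group so that the closest selected pair is as far apart as possible.
  Mestre, Trinh and Wirth (2026) asked whether a constant approximation factor
  is attainable in polynomial time.

  We give a deterministic polynomial-time $3$-approximation. It works for any
  number of groups, and more generally for the bases of any matroid. The same
  algorithm makes Haxell's theorem constructive with no loss: in a graph of
  maximum degree~$\Delta$ whose vertices are split into parts of size at
  least~$2\Delta$, it finds an independent transversal in polynomial time.
  Earlier polynomial-time algorithms needed parts of size
  $(2+\varepsilon)\Delta$. In place of augmenting trees, we iteratively relax a
  linear program that has one constraint per vertex.

  We also attain factor~$2$, which is optimal unless
  $\mathrm{P}=\mathrm{NP}$, in two settings: with exact fairness for every
  fixed~$m$, and with $(1-\varepsilon)k_i$ points per group for arbitrary~$m$,
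  provided every $k_i \ge 4\varepsilon^{-2}$.
\end{abstract}

\section{Introduction}

A common way to summarize a data set is to choose~$k$ of its items, no two of
which are alike. When dissimilarity is measured by a metric, this is the
\emph{Max-Min diversification} problem: maximize the smallest distance between
two chosen points. In the \emph{fair} version, due to Moumoulidou et
al.~\cite{MMM21}, each point belongs to one of~$m$ groups, and the summary has
to contain exactly~$k_i$ points of group~$i$. Without quotas, a greedy
algorithm is within a factor~$2$ of the optimum. With quotas, the known
polynomial-time guarantees grow almost linearly with~$m$, although no hardness
beyond factor~$2$ is known.

Mestre, Trinh and Wirth~\cite{MTW26} connected this gap to a question in graph
theory. An \emph{independent transversal} of a vertex-partitioned graph is an
independent set that meets each part once. Haxell's
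theorem~\cite{Haxell95,Haxell01} states that one exists if the graph has
maximum degree~$\Delta\ge1$ and all parts have size at least~$2\Delta$. Its
proof is an augmenting procedure with no known polynomial bound on the number
of steps. Mestre et al.\ turned this procedure into a $4$-approximation for
fair diversification, with running time exponential in~$k$. They left open
whether any constant factor can be had in polynomial time, and pointed out that
computing Haxell's transversal meets the same obstacle.

We solve both problems with one algorithm, which comes from a new and short
proof of Haxell's theorem by linear programming.

\subsection{Related Work}

For a single group, Ravi et al.~\cite{RRT94} proved that factor~$2$ is
achievable and that any smaller factor is NP-hard. For~$m$ groups, Moumoulidou
et al.~\cite{MMM21} obtained factor $3m-1$, and Addanki et al.~\cite{AMMM22}
obtained $m+1$. Adriaens and Tatti~\cite{AT25} reached $O(m/\sqrt{\log m})$
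when $k \le m$.

Three recent papers obtain constant factors with exact fairness, each in time
that is polynomial only when some parameter is small. Mestre et
al.~\cite{MTW26} obtain factor~$4$ in time $n^{O(1)}2^{O(k)}$ by rounding the
\emph{ball LP} of Addanki et al., whose integrality gap they show to be
exactly~$4$. Mahabadi et al.~\cite{MNS26} obtain factor~$6$ in time
$n^{O(1)}2^{O(m2^m)}$. Ansari et al.~\cite{AABMZ26} obtain factor~$4$ in
polynomial time for each fixed~$m$, and factor~$2$ for $m=2$. If it suffices to
take $(1-\varepsilon)k_i$ points from each group, then Mestre et al.\ achieve
factor~$2$ with a randomized algorithm, assuming
$k_i \ge 4\varepsilon^{-2}\ln(2m)$ for all~$i$.

The bound~$2\Delta$ in Haxell's theorem is sharp, by a construction of
Szab\'o and Tardos~\cite{ST06}. Aharoni, Berger and Ziv~\cite{ABZ07} proved a
weighted version, and Aharoni and Berger~\cite{AB06} extended the topological
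approach to the theorem from partitions to matroids. These proofs do not give
efficient algorithms. Building on work of Annamalai~\cite{Annamalai18}, Graf
and Haxell~\cite{GH20} find an independent transversal for parts of size
$2\Delta+1$, in time polynomial for each fixed~$\Delta$. For
unbounded~$\Delta$, Graf, Harris and Haxell~\cite{GHH22} handle parts of size
$(2+\varepsilon)\Delta$, with weights, in time polynomial for each
fixed~$\varepsilon$; see Harris~\cite{Harris23} for derandomization, and Hajebi
and Haxell~\cite{HH26} for a recent account. The lack of an algorithm
at~$2\Delta$ is noted, for example, by Harris~\cite{Harris20}.

Our method is an instance of \emph{iterative relaxation}, in which one
alternates between computing an extreme point and discarding constraints. The
paradigm goes back to Beck and Fiala~\cite{BF81} and is the subject of a book by
Lau, Ravi and Singh~\cite{LRS11}. Our contribution is the choice of constraints
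and the rule for discarding them.

\subsection{Our Results}

Section~\ref{sec:three} contains the main result, a deterministic
polynomial-time $3$-approximation with exact fairness
(Theorem~\ref{thm:three}). It improves on both the factor and the running time
of the general algorithms in~\cite{MTW26,MNS26,AABMZ26}, and it allows the
quotas to be replaced by an arbitrary matroid. The underlying rounding lemma
also gives a deterministic polynomial-time algorithm for Haxell's theorem and
its weighted version at the sharp bound~$2\Delta$ (Theorem~\ref{thm:haxell}).
An instance with~$21$ points shows that factor~$3$ is the limit for our LP, even
after a packing constraint is added for every set of small diameter.

Section~\ref{sec:few} gives an exactly fair $2$-approximation in time
$n^{O(m)}$ (Theorem~\ref{thm:few}). This determines the best polynomial-time
factor for every fixed number of groups, assuming $\mathrm{P}\ne\mathrm{NP}$.
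It was previously known only for $m \le 2$.

Section~\ref{sec:relaxed} returns to iterative relaxation and gives a
deterministic $2$-approximation with $(1-\varepsilon)k_i$ points per group,
whenever all $k_i \ge 4\varepsilon^{-2}$ (Theorem~\ref{thm:relaxed}). This
removes both the randomness and the dependence on~$m$ from the corresponding
result of Mestre et al.

\section{Preliminaries}\label{sec:prelim}

We largely keep the notation of~\cite{MTW26}. The input consists of a metric
space $(V,d)$ on~$n$ points, groups $X_1,\dots,X_m$ that partition~$V$, and
integers $1 \le k_i \le |X_i|$ with sum $k \ge 2$. The index of the group
of~$v$ is $\gr(v)$. A set $S\subseteq V$ is \emph{exactly fair} if
$|S\cap X_i| = k_i$ for all~$i$, and \emph{$\varepsilon$-fair} if
$|S \cap X_i| \ge (1-\varepsilon)k_i$ for all~$i$. Its \emph{diversity}
$\dv(S)$ is the least distance between two of its points, and~$\ell^*$ is the
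largest diversity of an exactly fair set. For $x\in\mathbb{R}^V$ and
$T \subseteq V$, put $x(T)=\sum_{u\in T}x(u)$.

The exactly fair sets are the bases of a partition matroid. In the
\emph{matroid version} of the problem we are given, by an oracle, any
matroid~$\cM$ on~$V$ of rank $k\ge2$, and~$\ell^*$ is the largest diversity of
a base. The word \emph{independent} will always refer to graphs, never to
matroids. If~$\rho$ is the rank function of~$\cM$, then the convex hull of its
bases is the \emph{base polytope}
\[
  \cB = \bigl\{\, y \in \mathbb{R}_{\ge0}^V :
     y(V)=k,\ \ y(T)\le\rho(T)\ \ \forall T\subseteq V \,\bigr\}\,.
\]
In the case of quotas,
$\cB=\{y\in[0,1]^V : y(X_i)=k_i \ \forall i\}$. We use two standard facts.
\begin{description}
\item[(F1)] Given a list of rational linear constraints and a rational linear
  objective, one can decide in polynomial time whether some point of~$\cB$
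  satisfies the constraints, and if so find an optimal extreme point of the
  resulting polytope~\cite{GLS88}.
\item[(F2)] The intersection of the base polytopes of two matroids on~$V$ is
  the convex hull of their common bases~\cite{Edmonds70}.
\end{description}
For quotas, (F1) is ordinary linear programming and (F2) is the integrality of
network flows.

\subsection{The conflict graph and the two-ball LP}

Let $B(p,r)=\{u\in V: d(p,u)<r\}$. The \emph{conflict graph}~$H_r$ joins two
distinct points when their distance is less than~$r$, so its independent sets
are the sets of diversity at least~$r$. In a graph, $N(v)$ and~$N[v]$ are the
open and closed neighborhoods of~$v$, and $N[T]=\bigcup_{v\in T}N[v]$.
In~$H_r$ we have $N[v]=B(v,r)$.

Given a guess~$\gamma$ for~$\ell^*$, the ball LP places at most one unit on
each ball of radius~$\gamma/2$. We constrain pairs of smaller balls instead.

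\begin{definition}
The \emph{two-ball LP at~$\gamma$} is the set~$\cQ_\gamma$ of all $x\in\cB$
such that
\[
  x\bigl(B(u,\gamma/3)\cup B(v,\gamma/3)\bigr)\le1
  \qquad\text{whenever } 0<d(u,v)<\gamma/3\,.
\]
\end{definition}

By the triangle inequality, any two points in such a union are at distance less
than~$\gamma$. Hence the indicator vector of an optimal solution lies
in~$\cQ_{\ell^*}$. Since~$\ell^*$ is the distance between two points, we can
try all pairwise distances and, by~(F1), find in polynomial time a value
$\gamma\ge\ell^*$ and a vector $x\in\cQ_\gamma$.

\section{3-approximation with exact fairness}\label{sec:three}

This section proves the following two theorems.

\begin{theorem}\label{thm:three}
There is a deterministic polynomial-time algorithm that returns an exactly fair
set~$S$ with $\dv(S)\ge\ell^*/3$. In the matroid version, it returns a base
with the same guarantee.
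\end{theorem}

\begin{theorem}\label{thm:haxell}
There is a deterministic polynomial-time algorithm that, given a graph of
maximum degree $\Delta\ge1$, a partition of its vertices into parts
$X_1,\dots,X_m$ of size at least~$2\Delta$, and rational vertex weights~$c$,
returns an independent transversal~$S$ with
$c(S)\ge\sum_i c(X_i)/|X_i|$.
\end{theorem}

Here~$\Delta$ is part of the input, and the exponent of the running time is an
absolute constant. Both theorems follow from a rounding lemma that makes no
reference to a metric.

\begin{lemma}\label{lem:round}
Let~$G$ be a graph on~$V$, let~$\cM$ be a matroid on~$V$ of rank $k\ge1$ with
base polytope~$\cB$, and let $c\in\mathbb{Q}^V$. Suppose we are given a
rational $x\in\cB$ such that
\begin{equation}\label{eq:edge}
  x\bigl(N(u)\cup N(v)\bigr)\le1\qquad\text{for every edge $uv$ of $G$}\,.
\end{equation}
Then we can find, in deterministic polynomial time, a base~$S$ of~$\cM$ that is
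independent in~$G$ and satisfies $c(S)\ge c\cdot x$.
\end{lemma}

The sets $N(u)\cup N(v)$ are familiar from existence proofs, notably
Meshulam's~\cite{Meshulam03}. Without the weights, the existence of~$S$ can be
deduced from his method and the theorem of Aharoni and Berger~\cite{AB06}. The
point of Lemma~\ref{lem:round} is the running time, and its proof uses neither
result.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Find $\gamma\ge\ell^*$ and $x\in\cQ_\gamma$ as in Section~\ref{sec:prelim}, and
let $G=H_{\gamma/3}$. For an edge~$uv$ we have
$N(u)\cup N(v)=B(u,\gamma/3)\cup B(v,\gamma/3)$, so~\eqref{eq:edge} holds.
Lemma~\ref{lem:round}, with $c=0$, returns a base of diversity at least
$\gamma/3\ge\ell^*/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:haxell}]
Take the matroid whose bases contain one vertex of each part, and put
$x(u)=1/|X_i|$ for $u\in X_i$. Then $x\in\cB$. Each set $N(u)\cup N(v)$ has at
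most~$2\Delta$ vertices, each of value at most $1/(2\Delta)$, so
Lemma~\ref{lem:round} applies.
\end{proof}

We next show that the factor~$3$ cannot be lowered by adding more packing
constraints. The proof of Lemma~\ref{lem:round} occupies the rest of the
section.

\subsection{Tight instance}

The ball LP and the two-ball LP both impose $x(T)\le1$ on certain sets~$T$ of
diameter less than~$\gamma$. Imposing this on \emph{all} such sets still leaves
a gap of~$3$. The graph and the partition below come from a construction of
Haxell and Wdowinski~\cite[Section~2.2]{HW24}; we equip them with a metric and
check the LP.

\begin{lemma}\label{lem:tight}
There is an instance with $n=21$, $m=7$, all $k_i=1$ and $\ell^*=1$, and a
vector $x\in\cB$, such that $x(T)\le1$ for every set~$T$ of diameter less
than~$3$.
\end{lemma}

\begin{proof}
Let $V=\{0,1,2\}\times\mathbb{Z}_7$, and join $(t,j)$ to $(t,j\pm3)$. This
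graph consists of three $7$-cycles. Let~$d$ be the minimum of the graph
distance and~$3$. Within a cycle, second coordinates that differ by $\pm3$,
$\pm1$ and $\pm2$ give distances $1$, $2$ and~$3$, respectively. Split
cycle~$t$ into
\[
  L_t=\{t\}\times\{0,1\},\qquad C_t=\{t\}\times\{2,3,4\},\qquad
  R_t=\{t\}\times\{5,6\}\,.
\]
The seven groups are $C_0$, $C_1$, $C_2$ and
\[
  L_1\cup\{(0,0)\},\qquad R_1\cup\{(0,1)\},\qquad
  L_2\cup\{(0,5)\},\qquad R_2\cup\{(0,6)\}\,.
\]

\emph{The fractional solution.} Let $x(u)=1/3$ for all~$u$. Each group has
three points, so $x\in\cB$. A set of diameter less than~$3$ lies in one cycle
and has no two second coordinates that differ by~$\pm2$. The pairs that differ
by~$\pm2$ themselves form a $7$-cycle, so the set has at most three points.

\emph{The optimum.} No independent set meets all of $L_t$, $C_t$ and~$R_t$.
Indeed, $(t,2)$ is adjacent to all of~$R_t$, and $(t,4)$ is adjacent to all
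of~$L_t$. Choosing $(t,3)$ leaves only $(t,1)$ and $(t,5)$, which are adjacent.
Now suppose that~$S$ is independent and exactly fair. It meets~$C_1$, so it
misses~$L_1$ or~$R_1$, and must therefore contain $(0,0)$ or $(0,1)$. Thus it
meets~$L_0$. In the same way, cycle~$2$ forces it to meet~$R_0$. It also
meets~$C_0$, which is impossible. Hence $\ell^*=1$.
\end{proof}

\subsection{Iterative relaxation}

Fix $G$, $\cM$, $c$ and~$x$ as in Lemma~\ref{lem:round}. The algorithm does not
try to preserve~\eqref{eq:edge}, which has too many constraints for a counting
argument at an extreme point. It uses~$x$ only to write down a new system, in
variables~$y$, with a single constraint for each vertex.

\begin{definition}
The \emph{guard} of a vertex $u\in\supp(x)$ is the inequality
\begin{equation}\label{eq:guard}
  \frac{1-x(N(u))}{x(u)}\;y(u)+y\bigl(N(u)\bigr)\le1\,.
\end{equation}
For $Z\subseteq W\subseteq\supp(x)$, let $P(W,Z)$ be the polytope of all
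$y\in\cB$ that vanish outside~$W$ and satisfy the guard of every
$u\in W\setminus Z$.
\end{definition}

The vector $y=x$ satisfies every guard with equality. We think of~$W$ as the
surviving vertices, and of~$Z$ as those whose guards have been discarded.
Algorithm~\ref{alg:relax} discards as many guards as it can while keeping~$Z$
independent.

\begin{algorithm}[ht]
\caption{Iterative relaxation.}\label{alg:relax}
\begin{algorithmic}[1]
\State $W\gets\supp(x)$, $Z\gets\varnothing$
\Repeat
  \State Extend $Z$ to a maximal independent set of $G[W]$\label{ln:extend}
  \State Let $y$ be an extreme point of $P(W,Z)$ maximizing $c\cdot y$
    \label{ln:lp}
  \State $D\gets\{u\in W: y(u)=0\}$
  \State $W\gets W\setminus D$, $Z\gets Z\setminus D$\label{ln:delete}
\Until{$D=\varnothing$}
\State \Return a heaviest base $S\subseteq W$ with exactly one vertex in each
  component of $G[W]$\label{ln:final}
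\end{algorithmic}
\end{algorithm}

The idea is easiest to see for a $\Delta$-regular graph with~$m$ parts of
size~$2\Delta$. There the guard of~$u$ reads $\Delta\,y(u)+y(N(u))\le1$. The
neighbors of a vertex $z\in Z$ still have their guards, so each has value at
most $(1-y(z))/\Delta$, and therefore $y(N[z])\le1$. The sets~$N[z]$ cover~$W$,
which has total value~$m$, so $|Z|\ge m$. On the other hand, an extreme point
with no zero in~$W$ must be determined by the~$m$ part equations and the
$|W|-|Z|$ guards, so $|Z|\le m$. When the loop stops, all these inequalities
are therefore tight. This forces $G[W]$ to consist of~$m$ components of
value~$1$, and Hall's theorem matches them to the parts.

\subsection{Correctness}

We now carry out this argument in general.

\begin{definition}
A pair $(W,Z)$ is \emph{good} if
\begin{description}
\item[(I1)] $Z\subseteq W\subseteq\supp(x)$ and $Z$ is independent, and
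\item[(I2)] $P(W,Z)$ contains a vector~$y$ with $c\cdot y\ge c\cdot x$.
\end{description}
\end{definition}

\begin{lemma}\label{lem:good}
The pair $(W,Z)$ is good throughout Algorithm~\ref{alg:relax}. In particular,
Line~\ref{ln:lp} always finds a vector~$y$, and $c\cdot y\ge c\cdot x$.
\end{lemma}

\begin{proof}
Condition (I1) is clear. At the start, $x$ witnesses (I2).
Line~\ref{ln:extend} only removes constraints. Line~\ref{ln:delete} sets to zero
coordinates at which the current~$y$ is already zero, and it adds no vertex to
$W\setminus Z$. So this~$y$ witnesses (I2) for the new pair.
\end{proof}

The next lemma is the only place where~\eqref{eq:edge} is used. It says that the
guards of the neighbors of~$z$ control all of~$N[z]$.

\begin{lemma}\label{lem:star}
Let $(W,Z)$ be good, let $y\in P(W,Z)$, and let $z\in Z$. Then $y(N[z])\le1$.
If equality holds, then $y(N(u)\setminus N[z])=0$ for every
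$u\in N(z)\cap W$.
\end{lemma}

\begin{proof}
Let $A=N(z)\cap W$, so that $y(N[z])=y(z)+y(A)$. If~$A$ is empty, the lemma
follows from $y(z)\le\rho(\{z\})\le1$. Otherwise $x(A)>0$. Since~$Z$ is
independent, $A\subseteq W\setminus Z$, so~$y$ satisfies the guard of each
$u\in A$. For such~$u$, put $e(u)=y(N(u)\setminus N[z])\ge0$. Then
\[
  y(N(u))=y(z)+y(N(u)\cap A)+e(u)\,.
\]
Multiply the guard of~$u$ by~$x(u)$ and sum over $u\in A$. This gives
\begin{equation}\label{eq:sum}
  \sum_{u\in A}\bigl(1-x(N(u))\bigr)y(u)
  +\sum_{u\in A}x(u)\,y(N(u)\cap A)
  +\sum_{u\in A}x(u)e(u)
  \le x(A)\bigl(1-y(z)\bigr)\,.
\end{equation}
The second sum adds $x(u)y(v)$ over all ordered pairs $(u,v)$ of adjacent
vertices of~$A$. It therefore equals $\sum_{u\in A}y(u)\,x(N(u)\cap A)$. So the
total coefficient of~$y(u)$ in the first two sums is
\[
  1-x(N(u))+x(N(u)\cap A)=1-x(N(u)\cup A)+x(A)\ge x(A)\,,
\]
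where we used $A\subseteq N(z)$ and~\eqref{eq:edge} for the edge~$uz$.
Substituting in~\eqref{eq:sum} and dividing by~$x(A)$, we obtain
\[
  y(z)+y(A)+\frac{1}{x(A)}\sum_{u\in A}x(u)e(u)\le1\,.
\]
Both claims follow, because $x(u)>0$ for all $u\in A$.
\end{proof}

The upper bound on~$|Z|$ is a dimension count. For a general matroid it needs
the usual uncrossing argument~\cite{LRS11}, which we include.

\begin{lemma}\label{lem:count}
Let~$y$ be an extreme point of $P(W,Z)$ that is positive on all of~$W$. Then
$|Z|\le k$.
\end{lemma}

\begin{proof}
For vectors that vanish outside~$W$, the rank constraint of~$T$ follows from
that of $T\cap W$, so only subsets of~$W$ matter. Call $T\subseteq W$
\emph{tight} if $y(T)=\rho(T)$. The empty set is tight, and so is~$W$, because
$k=y(W)\le\rho(W)\le k$. By submodularity of~$\rho$, unions and intersections
of tight sets are tight.

Take a maximal chain
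$\varnothing=T_0\subsetneq T_1\subsetneq\dots\subsetneq T_t=W$ of tight sets.
Since~$y$ is positive on~$W$, the integers $y(T_j)$ increase strictly from~$0$
to~$k$, and hence $t\le k$. If~$T$ is tight, then so is
$T_{j-1}\cup(T\cap T_j)$, which by maximality is $T_{j-1}$ or~$T_j$. So every
tight set is a union of some of the layers $T_j\setminus T_{j-1}$.

Consider vectors~$h$ supported on~$W$ that sum to zero on each layer, and on
which the left-hand side of~\eqref{eq:guard} vanishes for each
$u\in W\setminus Z$. These are $t+|W|-|Z|$ homogeneous linear equations
in~$|W|$ unknowns. If $|Z|>k$, they have a solution $h\ne0$. Adding a multiple
of~$h$ to~$y$ changes neither the value of a tight set nor the left-hand side
of a remaining guard. The other rank constraints within~$W$, and the
non-negativity constraints on~$W$, are strict at~$y$. So $y\pm\eta h\in P(W,Z)$
for small $\eta>0$, and~$y$ is not an extreme point.
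\end{proof}

\begin{lemma}\label{lem:end}
When the loop of Algorithm~\ref{alg:relax} ends, every connected component~$C$
of $G[W]$ has $y(C)=1$.
\end{lemma}

\begin{proof}
The last iteration deletes nothing. So~$Z$ is a maximal independent set
of~$G[W]$, and~$y$ is an extreme point of $P(W,Z)$ that is positive on~$W$. By
maximality, the sets~$N[z]$ with $z\in Z$ cover~$W$. Lemmas~\ref{lem:star}
and~\ref{lem:count} now give
\[
  k=y(W)\le\sum_{z\in Z}y(N[z])\le|Z|\le k\,.
\]
Hence $y(N[z])=1$ for every $z\in Z$. By the equality case of
Lemma~\ref{lem:star} and the positivity of~$y$, no edge of~$G[W]$ leaves
$N[z]\cap W$. This set is connected, so it is a component, and its value
is~$1$. These sets cover~$W$, so there are no other components.
\end{proof}

\subsection{Complexity}\label{sec:complexity}

Every iteration but the last deletes a vertex, and~$W$ never becomes empty.
The loop therefore runs at most~$n$ times. Each iteration solves one LP, which
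adds to~$\cB$ at most~$n$ guards and equations $y(u)=0$. The guards are computed
once, from the input~$x$, so the coefficients do not grow from one iteration to
the next. By~(F1), the loop takes polynomial time.

\subsection{Proof of Lemma~\ref{lem:round}}

\begin{proof}
Run the loop of Algorithm~\ref{alg:relax}, which takes polynomial time by
Section~\ref{sec:complexity}, and let~$W$ and~$y$ be its final values.
Let~$\cM'$ be the partition matroid on~$V$ whose bases consist of exactly one
vertex from each component of~$G[W]$. Its base polytope~$\cB'$ consists of the
non-negative vectors that vanish outside~$W$ and have value~$1$ on each
component. By Lemma~\ref{lem:end} we have $y\in\cB\cap\cB'$, and by
Lemma~\ref{lem:good} we have $c\cdot y\ge c\cdot x$.

To carry out Line~\ref{ln:final}, use~(F1) to find an extreme point of
$\cB\cap\cB'$ that maximizes~$c$. By~(F2) it is the indicator vector of a common
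base~$S$, and $c(S)\ge c\cdot y\ge c\cdot x$. The vertices of~$S$ lie in
different components of~$G[W]$, so~$S$ is independent in~$G$.
\end{proof}

\section{2-approximation with exact fairness and few groups}\label{sec:few}

Mestre et al.\ also asked whether a stronger LP can reach factor~$2$ with exact
fairness. Lemma~\ref{lem:tight} rules out LPs built from the packing constraints
considered there. When the number of groups is fixed, however, a direct search
reaches factor~$2$.

\begin{theorem}\label{thm:few}
There is a deterministic algorithm that returns an exactly fair set~$S$ with
$\dv(S)\ge\ell^*/2$ in time $(nk)^{m-1}n^{O(1)}$.
\end{theorem}

No smaller factor is possible in polynomial time unless
$\mathrm{P}=\mathrm{NP}$, even for one group~\cite{RRT94}.

The search is a recursive form of Haxell's augmenting procedure, as used
in~\cite{MTW26}. That procedure reserves a point it wishes to insert, and then
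tries to move the selected points that block it. We try every possibility for
the reserved point, so that in one branch all reserved points belong to an
optimal solution. Reserving them then excludes no further optimal points. Each
level of the recursion brings in a new group, which bounds the depth. Mahabadi
et al.~\cite{MNS26} bound the height of their repair trees in a similar way,
and the counting step in Lemma~\ref{lem:succeed} appears, for a single group, in
the two-group algorithm of Ansari et al.~\cite{AABMZ26}.

\subsection{Recursive augmentation}

Fix a guess~$\gamma$. In this section, neighborhoods and independence refer
to~$H_{\gamma/2}$. A \emph{partial solution} is an independent set~$M$ that
exceeds no quota, and group~$i$ is \emph{deficient} if $|M\cap X_i|<k_i$. For a
set~$Q$ of group indices, let $X(Q)=\bigcup_{i\in Q}X_i$.

Algorithm~\ref{alg:free} receives a partial solution~$M$, a nonempty set~$Q$ of
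indices, and a set~$F$ of reserved points. It tries to rearrange~$M$
outside~$X(Q)$ until some point of~$X(Q)$ can be added.

\begin{algorithm}[ht]
\caption{\textsc{Free}$(M,Q,F)$.}\label{alg:free}
\begin{algorithmic}[1]
\For{each $z\in X(Q)\setminus N[F\cup(M\cap X(Q))]$}
  \State $M'\gets M$
  \While{$z$ has a neighbor $v\in M'$}
    \State Call \textsc{Free}$(M',\,Q\cup\{\gr(v)\},\,F\cup\{z\})$
    \State If the call fails, abandon this $z$ and go on to the next
    \State Let $(M'',w)$ be the result of the call
    \If{$\gr(w)\in Q$}
      \State \Return $(M'',w)$\label{ln:early}
    \EndIf
    \State $M'\gets(M''\setminus\{v\})\cup\{w\}$\label{ln:swap}
  \EndWhile
  \State \Return $(M',z)$\label{ln:own}
\EndFor
\State \textbf{fail}
\end{algorithmic}
\end{algorithm}

\subsection{Correctness}

The first lemma holds whatever points are reserved. The second shows that the
search succeeds when they are reserved correctly.

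\begin{lemma}\label{lem:sound}
A call \textsc{Free}$(M,Q,F)$ makes at most~$nk$ direct recursive calls, each
with one more index in~$Q$. If it returns a pair $(\widehat M,\widehat w)$, then
\begin{description}
\item[(P1)] $\widehat M$ is independent, has as many points as~$M$ in every
  group, and agrees with~$M$ on~$X(Q)$;
\item[(P2)] $\widehat M\setminus M$ is disjoint from $N[F]$;
\item[(P3)] $\widehat w\in X(Q)\setminus N[\widehat M\cup F]$.
\end{description}
\end{lemma}

\begin{proof}
We use induction on $m-|Q|$. Fix~$z$. We show that~$M'$ satisfies (P1) and (P2)
each time the condition of the while loop is tested. This is clear the first
time.

Suppose that it holds, and that $v\in M'$ is a neighbor of~$z$. By (P1) and the
choice of~$z$, we have $\gr(v)\notin Q$. In particular, there is no recursive
call when $|Q|=m$, and otherwise the induction hypothesis applies to the call.
If it returns $(M'',w)$, then~$M''$ satisfies (P1) and (P2) with respect to
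$(M,Q,F)$. Moreover, $v\in M''$, no point of $M''\setminus M'$ is adjacent
to~$z$, and
\[
  w\in X(Q\cup\{\gr(v)\})\setminus N[M''\cup F\cup\{z\}]\,.
\]
If $\gr(w)\in Q$, then the pair returned in Line~\ref{ln:early} has all three
properties. Otherwise $\gr(w)=\gr(v)$, and Line~\ref{ln:swap} preserves (P1) and
(P2). In this iteration~$z$ loses its neighbor~$v$ in~$M'$ and gains none.

So the while loop runs at most~$k$ times for each of at most~$n$ choices
of~$z$. If Line~\ref{ln:own} is reached, then~$z$ has no neighbor in~$M'$. Also
$z\notin M'$ and $z\notin N[F]$, by (P1) and the choice of~$z$. This is (P3).
\end{proof}

\begin{lemma}\label{lem:succeed}
Let~$O$ be an exactly fair set with $\dv(O)\ge\gamma$, and let~$M$ be a partial
solution. If~$Q$ contains a deficient group and
$F\subseteq O\cap N[M\cap X(Q)]$, then \textsc{Free}$(M,Q,F)$ does not fail.
\end{lemma}

\begin{proof}
Again we use induction on $m-|Q|$. By the triangle inequality, a closed
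neighborhood contains at most one point of~$O$. Since~$Q$ contains a deficient
group, $|M\cap X(Q)|<|O\cap X(Q)|$. So some $z\in O\cap X(Q)$ lies outside
$N[M\cap X(Q)]$. The hypothesis on~$F$ gives $z\notin F$, and then
$z\notin N[F]$ because~$O$ is independent. Thus the for loop reaches~$z$,
unless it returns a pair earlier.

Consider a recursive call made for this~$z$. By Lemma~\ref{lem:sound} and its
proof, $M'$ is a partial solution with the same deficient groups as~$M$, and it
agrees with~$M$ on~$X(Q)$. The new reserved point~$z$ lies in~$O$ and is
adjacent to $v\in M'\cap X_{\gr(v)}$. So the call satisfies the hypotheses of
the lemma, and by induction it does not fail. Hence~$z$ is never abandoned, and
a pair is returned.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:few}}

\begin{proof}
For each pairwise distance $\gamma>0$, start from $M=\varnothing$ and repeat the
following~$k$ times. Choose a deficient group~$r$ and call
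\textsc{Free}$(M,\{r\},\varnothing)$. If the call fails, discard~$\gamma$. If it
returns $(\widehat M,\widehat w)$, replace~$M$ by
$\widehat M\cup\{\widehat w\}$, which by Lemma~\ref{lem:sound} is a partial
solution with one more point.

A guess that is not discarded yields an exactly fair set of diversity at
least~$\gamma/2$, and we output the best of these sets. By
Lemma~\ref{lem:succeed}, the guess $\gamma=\ell^*$ is not discarded. By
Lemma~\ref{lem:sound}, each top-level call generates $O((nk)^{m-1})$ calls in
total, and each of them does polynomial work of its own.
\end{proof}

\section{2-approximation with relaxed fairness}\label{sec:relaxed}

Finally, we apply iterative relaxation at factor~$2$, with no restriction
on~$m$.

\begin{theorem}\label{thm:relaxed}
There is a deterministic polynomial-time algorithm that, given a rational
$\varepsilon\in(0,1)$, returns a set~$S$ with $\dv(S)\ge\ell^*/2$ and
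\[
  (1-\varepsilon/2)(k_i-2/\varepsilon)\le|S\cap X_i|\le k_i\,,
  \qquad\forall\, 1\le i\le m\,.
\]
In particular, $S$ is $\varepsilon$-fair if every $k_i\ge4\varepsilon^{-2}$.
\end{theorem}

Here a set with fewer than two points has infinite diversity. At factor~$2$ the
guards only bound $y(N[z])$ by a constant $\lambda>1$. To compensate, we stop
working on a group once it needs at most~$\lambda$ more points.

\begin{proof}
Put $\delta=\varepsilon/2$ and $\lambda=(1-\delta)/\delta>1$. As in
Section~\ref{sec:prelim}, but using the ball LP, find $\gamma\ge\ell^*$ and
$x\in\cB$ with $x(N[u])\le1$ for all~$u$, where neighborhoods are taken in
$G=H_{\gamma/2}$. In this proof, the guard of $u\in\supp(x)$ is
\begin{equation}\label{eq:guard2}
  y(u)\le\lambda\,x(u)\bigl(1-y(N[u])\bigr)\,.
\end{equation}
For $y\ge0$ it implies $y(N[u])\le1$.

\emph{The invariant.} We maintain an independent set~$S$, a set
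$W\subseteq\supp(x)\setminus N[S]$, an independent set $Z\subseteq W$, and a
collection of \emph{open} groups whose union contains~$W$. The \emph{demand} of
group~$i$ is $t_i=(1-\delta)k_i-|S\cap X_i|$. Let~$P$ be the set of non-negative
vectors that vanish outside~$W$, satisfy the guards of $W\setminus Z$, and give
value at least~$t_i$ to each open group~$i$. We also maintain a vector $y\in P$
with all entries at most~$1$.

At the start, $S=Z=\varnothing$, $W=\supp(x)$, all groups are open, and
$y=(1-\delta)x$. The guards hold because $1-y(N[u])\ge\delta$.

\emph{The algorithm.} To \emph{delete} a vertex is to remove it from~$W$
and~$Z$ and set its $y$-value to zero. This preserves all remaining guards.
While some group is open, apply the first of the following rules that is
applicable.
\begin{enumerate}
\item If an open group has demand at most~$\lambda$, close it and delete its
  vertices in~$W$.
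\item If $y(u)=0$ for some $u\in W$, delete~$u$.
\item If~$u$ is an isolated vertex of~$G[W]$, add it to~$S$ and delete it.
\item Otherwise, extend~$Z$ to a maximal independent set of~$G[W]$, and
  replace~$y$ by an extreme point of~$P$.
\end{enumerate}
The first two rules clearly preserve the invariant. The third lowers one demand
by~$1$ and the value of that group by at most~$1$, so it does too. When the
fourth rule is applied, every vertex of~$W$ has a guard or has a neighbor with a
guard. Hence $P\subseteq[0,1]^V$, so an extreme point exists and the invariant
is again preserved.

\emph{Termination.} We claim that the fourth rule always produces a zero
in~$W$. Let $m'\ge1$ be the number of open groups. An extreme point that is
positive on~$W$ needs~$|W|$ tight constraints among the~$m'$ demands and the
$|W|-|Z|$ guards, so $|Z|\le m'$. For $z\in Z$, the guards of its neighbors give
\[
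  y(N[z])\le y(z)+\lambda\,x(N(z))\bigl(1-y(z)\bigr)\le\lambda\,.
\]
These neighborhoods cover~$W$, so $y(W)\le\lambda m'$. But every open group has
demand greater than~$\lambda$, a contradiction. Thus the fourth rule is always
followed by a deletion, and the algorithm stops within $m+2n$ steps. The
coefficients of each LP depend only on~$x$, $\varepsilon$ and the integers $k_i$
and $|S\cap X_i|$, so the running time is polynomial.

\emph{The guarantee.} The set~$S$ is independent, so $\dv(S)\ge\ell^*/2$. A
group receives a point only while its demand exceeds $\lambda>1$, so no quota is
exceeded. When group~$i$ is closed,
\[
  |S\cap X_i|\ge(1-\delta)k_i-\lambda=(1-\delta)(k_i-1/\delta)\,.
\]
If $k_i\ge4\varepsilon^{-2}=\delta^{-2}$, this is at least
$(1-\delta)^2k_i\ge(1-\varepsilon)k_i$.
\end{proof}

\section{Concluding remarks}

Assuming $\mathrm{P}\ne\mathrm{NP}$, the best polynomial-time factor for Fair
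Max-Min Diversification with exact fairness is~$2$ for each fixed number of
groups, and lies between~$2$ and~$3$ in general. We have not closed this last
gap. By Lemma~\ref{lem:tight}, an algorithm with a factor below~$3$ needs a
better upper bound on~$\ell^*$ than packing constraints on sets of small
diameter can give. It is also open whether factor~$2$ can be reached in time
$f(m)\,n^{O(1)}$.

Theorem~\ref{thm:haxell} settles the search problem for Haxell's degree
condition. Her proof also gives an independent transversal under a more general
hypothesis, stated in terms of dominating sets (see~\cite{GH20}). Our algorithm
needs the fractional solution in~\eqref{eq:edge}, and we do not know whether the
search problem under that hypothesis can be solved in polynomial time.

\end{document}
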